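\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\proof}{\noindent{\em Proof\ \ }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\step}[1]{\medskip\noindent{\em #1}\ }

\title{Bases for Weak Hilbert Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every separable weak Hilbert space has a Schauder basis. In fact these are exactly the spaces with a basis $(e_i)$ such that the $n$-dimensional subspaces of $[e_i:i>n]$ are uniformly Euclidean. The main step is a counterpart of the saturation phenomenon: in a weak Hilbert space, all non-Euclidean features of dimension $n$ disappear in a subspace of codimension $n$. We also construct weak Hilbert spaces showing that the quadratic estimate of Kadets and Mityagin in the complemented subspace theorem is best possible.
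\end{abstract}

\section{Introduction}

A recurring question in the local theory of Banach spaces is how much the large subspaces of a space know about the space itself. The theorems of Dvoretzky and Milman show that some subspaces, or subspaces of quotients, retain no information at all. Szarek and Tomczak-Jaegermann \cite{ST} found a limit to this loss of information. Given a $k$-dimensional space $V$, they constructed a space of dimension $O(k^2)$ which is {\em saturated} with $V$: each subspace of at least half the dimension contains a 1-complemented isometric copy of $V$. In general, therefore, passing to a proportional subspace does not produce a regular space.

This paper concerns the class of spaces for which it always does. Following Pisier \cite{P1}, who built on work with Milman \cite{MP}, one calls $X$ a {\em weak Hilbert space} if there are $\delta,C>0$ such that every finite dimensional $E\subset X$ has a subspace of dimension at least $\delta\dim E$ which is $C$-Euclidean and $C$-complemented in $X$. The 2-convexified Tsirelson space is the basic non-Hilbertian example.

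Although the definition speaks only of finite dimensional subspaces, it has strong global consequences. Weak Hilbert spaces are reflexive (Johnson) and have the approximation property (Pisier); see Chapters 14 and 15 of \cite{P2}. They have the uniform approximation property with linear growth \cite{JP}. Maurey and Pisier showed that the separable ones have finite dimensional decompositions (see \cite{Ma}). The remaining question, which dates from the beginning of the theory (cf.\ \cite{P2}, \cite{C}), is whether they have bases. Nielsen and Tomczak-Jaegermann \cite{NT} proved this for subspaces of weak Hilbert lattices. Komorowski \cite{Ko} showed that there need not be an unconditional basis.

We answer the question affirmatively, and obtain a characterization of weak Hilbert spaces in terms of bases. The new ingredient is that such spaces resist saturation with a polynomial bound on the codimension. Johnson's theorem that they are asymptotically Hilbertian (\cite{P2}, Chapter 14) is the qualitative form of this statement. We replace the compactness in that result by a finite random construction. In the opposite direction, we use the probabilistic method of Gluskin \cite{G} and of \cite{ST} to build weak Hilbert spaces which are nearly as far from Euclidean as our theorem permits. They also determine the optimal exponent in the theorem of Lindenstrauss and Tzafriri \cite{LT} on complemented subspaces.

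Section \ref{results} contains the statements and some of their consequences. Bases are constructed in Section \ref{main} and the examples in Section \ref{example}. The Appendix proves the version of the theorem of \cite{JP} that we need.

All spaces are real, and unexplained notation is as in \cite{P2} and \cite{T}. We write $|\cdot|$ for Euclidean norms and for cardinality, and $\|\cdot\|_{S_1}$ for the trace norm. We use the following form of the definition (\cite{P1}; \cite{P2}, Chapter 15): $X$ is a weak Hilbert space if and only if
$$
w(X):=\sup\Bigl\{\bigl|\det\bigl(f_j(x_i)\bigr)_{i,j\le r}\bigr|^{1/r}:\ r\ge1,\ x_i\in B_X,\ f_j\in B_{X^*}\Bigr\}
$$
is finite. This constant does not increase on subspaces or quotients, and $w(X^*)=w(X)$.

Let $d_n(Y)$ be the supremum of $d(E,\ell_2^{\dim E})$ over the subspaces $E\subset Y$ of dimension at most $n$. Let $t_n(Y)$ and $c_n(Y)$ be the Rademacher type 2 and cotype 2 constants computed with $n$ vectors (and second moments). Both are submultiplicative in $n$ and at most $d_n(Y)$. Kwapie\'n's theorem and Tomczak-Jaegermann's theorem on computing these constants with few vectors (see \cite{T}) give $d_n\le Ct_nc_n$ with an absolute constant $C$. Hence, for positive integers $n$ and $\kappa$,
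\begin{equation}\label{sub}
d_{n^\kappa}(Y)\le C\bigl(t_n(Y)c_n(Y)\bigr)^\kappa\le C\,d_n(Y)^{2\kappa}.
\end{equation}

\section{Description of results}\label{results}

The main result is the following.

\begin{thm}\label{basis}
A separable Banach space $X$ is a weak Hilbert space if and only if it has a Schauder basis $(e_i)$ such that
$$
\sup_n\ d_n\bigl([e_i:i>n]\bigr)<\infty .
$$
This supremum and the basis constant can be bounded in terms of $w(X)$ alone, and $w(X)$ can be bounded in terms of them.
\end{thm}

It follows that all subspaces and quotients of a separable weak Hilbert space have bases. The theorem also says that the familiar tail property of the 2-convexified Tsirelson space is the only way in which a separable space can be weak Hilbert.

Since the bounds are uniform, the result has finite dimensional content. Mankiewicz and Tomczak-Jaegermann (\cite{MT}, Section 5) proved that a finite dimensional space whose subspaces and quotients have well-bounded basis constants has a well-bounded weak Hilbert constant. Theorem \ref{basis} gives the converse.

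The proof rests on the next statement, which does not require separability.

\begin{thm}\label{erase}
Let $X$ be a weak Hilbert space. For every $N\ge1$ there is a subspace $Y\subset X$ of codimension at most $N$ with $d_N(Y)\le K$, where $K$ depends only on $w(X)$.
\end{thm}

In the spaces of \cite{ST}, an arbitrary $N$-dimensional feature survives in every subspace of codimension at most $cN^2$. In a weak Hilbert space, one subspace of codimension $N$ erases all of them. By (\ref{sub}), the theorem also shows that the definition improves itself: for each $\ep>0$, an $n$-dimensional space $X$ has a subspace of codimension at most $n^\ep$ whose distance to Euclidean space is bounded in terms of $w(X)$ and $\ep$.

If $\dim X=n\ge16$, the basis that we construct consists of $O(\log\log n)$ uniformly Euclidean and uniformly complemented blocks. Therefore
\begin{equation}\label{loglog}
d(X,\ell_2^n)\le K\log\log n,
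\end{equation}
with $K$ depending only on $w(X)$. This may be compared with the bound of order $\log n$ in \cite{P1}. Our last theorem shows that (\ref{loglog}) is close to optimal. Let $\lambda(X)$ be the least $\lambda$ such that every closed subspace of $X$ is $\lambda$-complemented.

\begin{thm}\label{sharp}
For every $\beta\in(0,1)$ there are a constant $C$ and spaces $X$ of arbitrarily large finite dimension $n$ such that
$$
w(X)\le C,\qquad d(X,\ell_2^n)\ge C^{-1}(\log\log n)^\beta,\qquad
\lambda(X\oplus_2\ell_2)\le C\,d(X,\ell_2^n)^{1/2}.
$$
\end{thm}

Lindenstrauss and Tzafriri \cite{LT} proved that a space with $\lambda(X)<\infty$ is isomorphic to a Hilbert space. Kadets and Mityagin \cite{KM} showed that in infinite dimensions the distance is at most $C\lambda(X)^2$; see \cite{Ka} for the history and for the case of $\lambda$ close to 1. To our knowledge it was not known whether this estimate can be improved. By Theorem \ref{sharp} it is optimal up to the constant. Since $\lambda(X)\le\lambda(X\oplus_2\ell_2)$, no smaller exponent is possible in finite dimensions either.

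\section{The main construction}\label{main}

In this section $X$ is a weak Hilbert space and $w=w(X)$. The letters $K$ and $\kappa$ denote constants that depend only on $w$ and may change from line to line; $\kappa$ is an integer. We say that an operator $T$ on $X$ {\em fixes} $E\subset X$ if $Tx=x$ on $E$, and that it fixes $F\subset X^*$ if $f\circ T=f$ for $f\in F$.

We begin with two known facts. The first is a form of weak type 2.

\begin{lemma}\label{upper}
Let $x_1,\dots,x_r\in B_X$ and $\delta\in(0,1)$. There is an orthogonal projection $P$ on $\R^r$ of corank at most $\delta r$ such that
$$
\Bigl\|\sum_i(Pc)_ix_i\Bigr\|\le\Lambda|c|\quad\mbox{for all }c\in\R^r,\qquad\mbox{where }\Lambda=w\sqrt{e/\delta}.
$$
\end{lemma}

\proof Let $uc=\sum c_ix_i$ and $k=\lfloor\delta r\rfloor+1$. Suppose that $u$ has norm greater than $\Lambda$ on every subspace of codimension less than $k$. We can then choose $f_1,\dots,f_k\in B_{X^*}$ successively so that each $u^*f_j$ is at distance greater than $\Lambda$ from the span of its predecessors. The Gram determinant of these vectors exceeds $\Lambda^{2k}$. By the Cauchy--Binet formula it is at most $\binom rkw^{2k}\le(ew^2/\delta)^k$, a contradiction. \qed

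The second is a weak form of the theorem of Johnson and Pisier \cite{JP}. We need the constant to depend only on $w$, and so we give a proof in the Appendix.

\begin{lemma}\label{uap}
There is $K_0=K_0(w)\ge1$ such that, whenever $E\subset X$ and $F\subset X^*$ have dimension at most $n$, there is an operator $T$ fixing $E$ and $F$ with $\|T\|\le K_0$ and $\rank T\le K_0n^4$.
\end{lemma}

Theorem \ref{erase} will follow from the next proposition, applied to $X$ and to $X^*$.

\begin{prop}\label{type}
For every $n$ there is a subspace $Y\subset X$ of codimension at most $18K_0n^{17}$ with $t_n(Y)\le K$.
\end{prop}

\proof Fix $n$. For a subspace $Y$ put
$$
\tau(Y)=\sup\Bigl\{n^{-1/2}\,\E\Bigl\|\sum_{m\le n}\ep_mx_m\Bigr\|:\ x_m\in B_Y\Bigr\}\le\sqrt n ,
$$
where the $\ep_m$ are independent random signs. We have
\begin{equation}\label{equal}
t_n(Y)\le4\tau(Y).
\end{equation}
Indeed, let $\sum\|x_m\|^2=n$, and replace each $x_m\ne0$ by $k_m=\lceil\|x_m\|^2\rceil$ copies of $x_m/\sqrt{k_m}$. This gives at most $2n$ vectors in $B_Y$, so their Rademacher sum has expected norm at most $2\tau(Y)\sqrt n$. By the Khintchine inequality and the contraction principle, that of the original sum is at most $\sqrt2$ times as large. Passing to the second moment costs another factor $\sqrt2$ \cite{LO}.

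Set $\delta=120^{-2}$ and let $\Lambda$ be as in Lemma \ref{upper}. We shall prove that {\em if $\tau(Y)>12K_0^2\Lambda^3$, then $Y$ has a subspace $Y'$ of codimension at most $18K_0n^{16}$ in $Y$ with $\tau(Y')\le\tau(Y)/2$.} Starting from $X$, at most $n$ applications of this statement give the proposition.

Suppose that $\tau=\tau(Y)>0$ and that there is no such $Y'$. Write $t=t_n(Y)$. The argument has three steps.

\smallskip\noindent
{\em I.} We find many separated subspaces of $Y$, each witnessing the size of $\tau$.\\
{\em II.} We arrange the witnesses as the columns of an array. Summing by rows, we show that a random sum of the array is close to a vector of small norm.\\
{\em III.} Summing by columns, we show that this is impossible for large $\tau$.

\step{Step I. Separated witnesses.}
Let $R=2n^3$. We construct vectors $x_{mi}\in B_Y$ $(m\le n,\ i\le R)$ and operators $V_i$ such that, with $E_i=\operatorname{span}\{x_{mi}:m\le n\}$,
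\begin{equation}\label{witness}
\E\Bigl\|\sum_m\ep_mx_{mi}\Bigr\|>\frac{\tau\sqrt n}2,\qquad \|V_i\|\le2K_0^2,\qquad
V_i|_{E_i}=I,\qquad V_i|_{E_j}=0\ \ (j\ne i).
\end{equation}
At stage $i$, use Lemma \ref{uap} to choose $S_i$ fixing $E_1+\dots+E_{i-1}$, with rank at most $K_0(2n^4)^4$. Let
$$
Y_i=Y\cap\ker S_i\cap\bigcap_{j<i}\ker V_j .
$$
Each $V_j$ will have rank at most $K_0n^4$, so $Y_i$ has codimension at most $18K_0n^{16}$ in $Y$. Thus $\tau(Y_i)>\tau/2$, and we can choose the $x_{mi}$ in $B_{Y_i}$. Take $T_i$ fixing $E_i$ and put $V_i=T_i(I-S_i)$. All the conditions in (\ref{witness}) hold.

For $z=(z_i)\in E_1\times\dots\times E_R$ write
$$
[z]=\Bigl(\frac1R\sum_i\|z_i\|^2\Bigr)^{1/2},\qquad \bar z=\frac1{\sqrt R}\sum_iz_i\in X .
$$
The norm $[\cdot]$ satisfies the type 2 inequality for $n$ vectors with constant $t$, for Rademacher and hence also for Gaussian coefficients. We do not compare $[z]$ with $\|\bar z\|$ directly. The norm $[\cdot]$ serves only to measure errors.

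\step{Step II. Summing by rows.}
Let $\sigma=(\sigma_{mi})$ be independent random signs, let $\sigma_m\in\R^R$ be the $m$-th row, and let $g$ be an independent standard Gaussian vector in $\R^n$. Put
$$
z_m=(\sigma_{mi}x_{mi})_{i\le R},\qquad \zeta=\sum_mg_mz_m .
$$
Let $P_m$ be the projection given by Lemma \ref{upper} for $(x_{mi})_{i\le R}$, and set $z'_m=((P_m\sigma_m)_ix_{mi})_{i\le R}$. Then
$$
\|\bar z'_m\|\le\Lambda,\qquad \E[z_m-z'_m]^2\le R^{-1}\E|(I-P_m)\sigma_m|^2\le\delta .
$$
Apply Lemma \ref{upper} again, now to the vectors $\bar z'_m/\Lambda$. We obtain a projection $P=P(\sigma)$ on $\R^n$ of corank at most $\delta n$. For $\zeta'=\sum_m(Pg)_mz'_m$ we have
\begin{equation}\label{small}
\|\bar\zeta'\|\le\Lambda^2|g| .
\end{equation}
We claim that
\begin{equation}\label{close}
\E[\zeta-\zeta']\le4t\sqrt{\delta n}.
\end{equation}
To see this, write
$$
\zeta-\zeta'=\sum_m(Pg)_m(z_m-z'_m)+\sum_m((I-P)g)_mz_m .
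$$
Given $\sigma$, the vectors $Pg$ and $(I-P)g$ are independent and centered. By Jensen's inequality, replacing $Pg$ by $g$ can only increase the expected norm of the first sum. That expectation is therefore at most $t\sqrt{\delta n}$.

The second sum has expected norm at most $\sqrt{\delta n}\;\E b(\sigma)$, where
$$
b(\sigma)=\sup_{|c|=1}\Bigl[\sum_mc_mz_m\Bigr]\le\sqrt n .
$$
For a fixed unit vector $c$, the quantity $[\sum c_mz_m]^2$ is an average of $R$ independent variables with values in $[0,n]$ and means at most $t^2$. By Hoeffding's inequality it exceeds $t^2+1$ with probability at most $e^{-2R/n^2}=e^{-4n}$. The sphere has a $\frac12$-net of at most $5^n$ points. So $b(\sigma)\le2\sqrt{t^2+1}$ outside an event of probability $10^{-n}$. Since $t\ge1$, we get $\E b(\sigma)\le3t$, and (\ref{close}) follows.

\step{Step III. Summing by columns.}
We may assume that $\sigma_{mi}=\rho_i\sigma^0_{mi}$, where all the $\rho_i$ and $\sigma^0_{mi}$ are independent signs, independent of $g$. Then $\zeta_i=\rho_i\zeta^0_i$, where $\zeta^0_i=\sum_mg_m\sigma^0_{mi}x_{mi}$.

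Fix $\sigma^0$ and $g$ for the moment. Choose $\phi_i\in B_{X^*}$ with $\phi_i(\zeta^0_i)=\|\zeta^0_i\|$. Lemma \ref{upper}, applied in $X^*$ to the functionals $\phi_i\circ V_i/(2K_0^2)$, gives a projection $Q$ on $\R^R$ of corank at most $\delta R$. It does not depend on $\rho$. The functional
$$
f=\frac1{\sqrt R}\sum_i(Q\rho)_i\,\phi_i\circ V_i
$$
has norm at most $2K_0^2\Lambda$. By (\ref{witness}), for every $z$,
$$
f(\bar z)=\frac1R\sum_i(Q\rho)_i\,\phi_i(z_i),\qquad\mbox{and so}\quad|f(\bar z)|\le[z].
$$
Together with (\ref{small}) this gives $f(\bar\zeta)\le[\zeta-\zeta']+2K_0^2\Lambda^3|g|$. On the other hand, since $\sum_i(1-Q_{ii})^2\le\delta R$,
$$
\E_\rho f(\bar\zeta)=\frac1R\sum_iQ_{ii}\|\zeta_i^0\|\ge\frac1R\sum_i\|\zeta^0_i\|-\sqrt\delta\,[\zeta^0].
$$
Consequently
$$
\frac1R\sum_i\|\zeta_i^0\|\le\sqrt\delta\,[\zeta^0]+\E_\rho[\zeta-\zeta']+2K_0^2\Lambda^3|g| .
$$
We now average over $\sigma^0$ and $g$. By (\ref{witness}) and Jensen's inequality, $\E\|\zeta^0_i\|\ge\sqrt{2/\pi}\,\tau\sqrt n/2\ge\tau\sqrt n/3$. Also $\E[\zeta^0]\le t\sqrt n$. Using (\ref{close}) and (\ref{equal}) we obtain
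$$
\frac\tau3\le5t\sqrt\delta+2K_0^2\Lambda^3\le\frac\tau6+2K_0^2\Lambda^3 .
$$
Thus $\tau\le12K_0^2\Lambda^3$, as required. \qed

\noindent{\em Proof of Theorem \ref{erase}\ \ }
Let $n\ge2$, and let $Y_1\subset X$ and $Y_2\subset X^*$ be given by Proposition \ref{type}. Since $X$ is reflexive, $Y_2=Z^\perp$ for a subspace $Z\subset X$ of dimension at most $Kn^{17}$. Let $T$ fix $Z$ as in Lemma \ref{uap}, and put $Y=Y_1\cap\ker T$. Then $Y$ has codimension at most $K_1n^{68}$, with $K_1=K_1(w)$, and $t_n(Y)\le K$.

Given $x_1,\dots,x_n\in Y$, choose $\phi_m\in X^*$ with $\|\phi_m\|=\|x_m\|$ and $\phi_m(x_m)=\|x_m\|^2$. The functionals $f_m=\phi_m\circ(I-T)$ belong to $Y_2$, and $f_m(x_m)=\|x_m\|^2$. Hence
$$
\sum\|x_m\|^2=\E\Bigl\langle\sum\ep_mf_m,\sum\ep_mx_m\Bigr\rangle
\le K\Bigl(\sum\|x_m\|^2\Bigr)^{1/2}\Bigl(\E\Bigl\|\sum\ep_mx_m\Bigr\|^2\Bigr)^{1/2}.
$$
Thus $c_n(Y)\le K$.

If $N<2^{68}K_1$, the theorem holds with $Y=X$. Otherwise take the largest $n$ with $K_1n^{68}\le N$. Then $n\ge2$ and $N\le n^\kappa$, and (\ref{sub}) gives $d_N(Y)\le K$. \qed

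Next we turn the operators of Lemma \ref{uap} into projections. The device of adding a copy of the defect of an almost idempotent operator is a standard one, going back to Johnson (cf.\ \cite{C}). It applies here because the defect is Euclidean.

\begin{lemma}\label{proj}
Let $N\ge2$, and let $E\subset X$ and $F\subset X^*$ have dimension at most $N$. There is a projection $P$ fixing $E$ and $F$ such that
$$
\|P\|\le K,\qquad \rank P\le N^\kappa,\qquad d_N(\ker P)\le K .
$$
\end{lemma}

\proof Take $Y$ from Theorem \ref{erase}. All the finite dimensional subspaces of $Y$ that occur below have dimension at most $N^\kappa$, so they are $K$-Euclidean by (\ref{sub}). The operators $T,T',T''$ below come from Lemma \ref{uap}.

Let $T$ fix $E$ and $F+Y^\perp$. Then $(I-T)X\subset Y$. In particular $Z=(I-T)TX$ is contained in both $Y$ and $TX$. Let $T'$ fix $TX$. If $\dim(\ker T\cap\ker T')<\dim Z$, then $\dim X\le N^\kappa$ and we take $P=I$.

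Otherwise choose $H\subset\ker T\cap\ker T'$ with $\dim H=\dim Z$, and let $T''$ fix $H$. The space $(I-T)T''X\subset Y$ is $K$-Euclidean and contains $H$. So there is a projection $\pi$ of norm at most $K$ from this space onto $H$. The operator
$$
Q=\pi(I-T)T''(I-T')
$$
is a projection of $X$ onto $H$, with $\|Q\|\le K$ and $QT=TQ=0$. Choose an isomorphism $J:Z\to H$ with $\|J\|,\|J^{-1}\|\le K$, and define
$$
A=T+J^{-1}Q:X\to TX,\qquad B=I+J(I-T):TX\to X .
$$
For $y\in TX$ we have $ABy=Ty+(I-T)y=y$. Therefore $P=BA$ is a projection with $\|P\|\le K$ and $\rank P=\rank T$.

If $x\in E$, then $Tx=x$ and $Qx=0$, so $Px=x$. If $f\in F+Y^\perp$, then $f\circ T=f$, so $f$ vanishes on $H$ and on $Z$. It follows that $f(Px)=f(Ax)=f(Tx)=f(x)$ for all $x$. In particular $\ker P\subset Y$. \qed

The following observation will be used here and in the next section to verify that a space is weak Hilbert.

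\begin{lemma}\label{det}
Let $M=M_1+M_2$ be an $r\times r$ matrix with entries in $[-1,1]$. If $\rank M_1\le4\sqrt r$ and $\|M_2\|_{S_1}\le Dr$, where $D\ge1$, then $|\det M|\le(CD)^r$ with an absolute constant $C$.
\end{lemma}

\proof Let $q=\rank M_1$. The singular numbers satisfy $s_j(M)\le r$ and $s_{j+q}(M)\le s_j(M_2)\le Dr/j$. Hence $|\det M|\le r^{4\sqrt r}(Dr)^r/r!$. \qed

\noindent{\em Proof of Theorem \ref{basis}\ \ }
Let $X$ be a separable weak Hilbert space, and let $(x_k)$ be dense in $X$. With $\kappa$ now fixed as in Lemma \ref{proj}, set $N_1=2$ and $N_{k+1}=N_k^{\kappa+1}$. Put $P_0=0$.

Suppose that $P_{k-1}$ has been defined and has rank less than $N_k$. Apply Lemma \ref{proj} with $N=N_k$, with $F=P_{k-1}^*X^*$, and with a subspace $E\supset P_{k-1}X+\R x_k$ of dimension $\min\{N_k,\dim X\}$. The resulting projection $P_k$ has rank less than $N_{k+1}$, and
$$
P_kP_{k-1}=P_{k-1}P_k=P_{k-1}.
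$$
The projections $P_k$ are uniformly bounded and their ranges have dense union. If $\dim X<\infty$, we stop as soon as $P_k=I$. This happens after $O(\log\log\dim X)$ steps.

Since $N_{k+2}=N_k^{(\kappa+1)^2}$, inequality (\ref{sub}) gives
\begin{equation}\label{tail}
d_{N_{k+2}}(\ker P_k)\le K\qquad(k\ge1).
\end{equation}
This also holds for $k=0$, because $N_2$ depends only on $w$. The block $(P_{k+1}-P_k)X$ lies in $\ker P_k$ and has dimension less than $N_{k+2}$. So it is $K$-Euclidean, which in particular proves (\ref{loglog}).

Choose a basis of each block that is orthonormal for a $K$-equivalent Euclidean norm, and list these bases consecutively as $(e_i)$. Every partial sum projection has the form $P_k+\pi(P_{k+1}-P_k)$, where $\pi$ is a projection of norm at most $K$ on the block. Hence $(e_i)$ is a Schauder basis with constant at most $K$. If $\rank P_k\le n<\rank P_{k+1}$, then $[e_i:i>n]\subset\ker P_k$ and $n<N_{k+2}$. So (\ref{tail}) gives the estimate for the tails.

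Conversely, let $(e_i)$ be a basis with partial sum projections $S_n$, and suppose that $\|S_n\|\le D$ and $d_n([e_i:i>n])\le D$ for all $n$. Given $x_1,\dots,x_r\in B_X$ and $f_1,\dots,f_r\in B_{X^*}$, let $n=\lceil\sqrt r\,\rceil$. The matrix $(f_j(S_nx_i))$ has rank at most $n$. By (\ref{sub}), the vectors $(I-S_n)x_i$ span a $CD^4$-Euclidean space. Therefore the matrix $(f_j((I-S_n)x_i))$ has trace norm at most $CD^4(1+D)r$. Lemma \ref{det} now bounds $w(X)$. \qed

\section{Spaces all of whose subspaces are well complemented}\label{example}

We prove Theorem \ref{sharp}. Constants $c$ and $C$ may now depend on $\beta$, and $S$ is a large integer.

The space will consist of $S$ Euclidean blocks of very different dimensions. Its unit ball and the dual ball both contain long vectors spread over all the blocks. These two families have nearly the same covariance, which forces a large distance to Euclidean space. But they are random and independent, so no operator of small nuclear norm can match them in many blocks at once.

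For $a\in\R^S$ let
$$
h(a)^2=\frac1{2\pi}\int_{-\pi}^{\pi}\Bigl|\sum_sa_se^{is\theta}\Bigr|^2|\theta|^\beta\,d\theta,
\qquad \ell=\max\{|a|:h(a)\le1\}.
$$
By Babenko's theorem \cite{B}, the trigonometric system is a basis of $L_2(|\theta|^\beta d\theta)$. Consequently
\begin{equation}\label{bab}
h\bigl((0,\dots,0,a_s,\dots,a_S)\bigr)\le Ch(a),\qquad |a_s|\le Ch(a)\qquad(s\le S).
\end{equation}
The usual estimate of the Dirichlet kernel gives $h((1,\dots,1))^2\le CS^{1-\beta}$. Thus $cS^\beta\le\ell^2\le CS$.

Set
$$
n_1=2^{120S},\quad n_{s+1}=n_s^{12},\quad m_s=n_s^{1/6},\quad \eta_s=n_s^{-1/3},\quad n=n_1+\dots+n_S,\quad N=n^3 .
$$
Then $m_{s+1}=n_s^2$ and $\log\log n\le CS$. Also $\log N=o(n_1^{1/3})$ as $S\to\infty$. We identify $\R^n$ with $\bigoplus_{s\le S}\R^{n_s}$.

\begin{lemma}\label{random}
For large $S$ there are unit vectors $g_{s,i},g'_{s,i}\in\R^{n_s}$ $(s\le S,\ i\le N)$ with the following properties.

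\smallskip\noindent
{\rm(a)} For each $s$, the inner product of any two of these $2N$ vectors is at most $\eta_s$ in absolute value.

\noindent
{\rm(b)} For each $s$ and each $U\in O(n_s)$ there is a set $J$ with $|J|\le2n_s^{7/4}$ such that $|\langle g_{s,i},Ug'_{s,j}\rangle|\le\eta_s$ whenever $i,j\notin J$.

\noindent
{\rm(c)} The vectors $\xi_i=(\sqrt{n_s}\,g_{s,i})_s\in\R^n$ satisfy $N^{-1}\sum_i\xi_i\otimes\xi_i\ge\frac12I$, and the same holds with $g'$ in place of $g$.
\end{lemma}

\proof Take all the vectors independent, with independent coordinates $\pm n_s^{-1/2}$. Hoeffding's inequality and a union bound give (a) with probability tending to 1. They also show that all entries of the matrices in (c) are within $1/(2n)$ of those of $I$ with probability tending to 1. This gives (c).

For (b), take an $\eta_s/2$-net of $O(n_s)$ in the operator norm, of cardinality at most $(C/\eta_s)^{n_s^2}$. For fixed $U$, call $(i,j)$ {\em bad} if $|\langle g_{s,i},Ug'_{s,j}\rangle|>\eta_s/2$. This has probability at most $2\exp(-n_s^{1/3}/8)$. The events are independent along a {\em matching}, that is, a family of pairs with distinct $i$'s and distinct $j$'s. The probability that some $U$ in the net has a matching of $q=n_s^{7/4}$ bad pairs is therefore at most
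$$
(C/\eta_s)^{n_s^2}\bigl(2N^2\exp(-n_s^{1/3}/8)\bigr)^q .
$$
Since $\frac74+\frac13>2$, the sum of these bounds over $s$ tends to 0. Now approximate an arbitrary $U$ by a point of the net, and let $J$ consist of all indices occurring in a maximal matching of pairs that are bad for that point. \qed

Consider arrays $c=(c_{s,i})_{s\le S,\,i\le N}$ with rows $c_s\in\R^N$ and columns $c^i\in\R^S$. Put $h(c)^2=\sum_ih(c^i)^2$, so that $|c|\le\ell\,h(c)$. Call $c$ {\em sparse} if each row $c_s$ has at most $m_s$ nonzero entries. Define
$$
G_sc_s=\sum_ic_{s,i}\,g_{s,i},\qquad Gc=(G_sc_s)_s\in\R^n ,
$$
and define $G'_s$ and $G'$ in the same way from the $g'_{s,i}$. By (a), for sparse $c$ and $c'$,
\begin{equation}\label{rip}
|Gc|\le2|c|,\qquad |G'c'|\le2|c'|,\qquad |\langle Gc,G'c'\rangle|\le n_1^{-1/6}|c||c'|\le\ell^{-2}|c||c'| .
\end{equation}
Let
$$
\cK=\{Gc:\ c\mbox{ sparse},\ h(c)\le1\},\qquad \cK'=\{G'c:\ c\mbox{ sparse},\ h(c)\le1\}.
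$$
By (\ref{rip}), $\cK\subset(\cK')^\circ$. We define $X$ by $B_X=\conv\mathcal A$, where
$$
\mathcal A=\cK\cup\bigl(B_2^n\cap(\cK')^\circ\bigr),\qquad \mathcal A'=\cK'\cup\bigl(B_2^n\cap\cK^\circ\bigr).
$$
Then $B_{X^*}=\cK^\circ\cap\conv(B_2^n\cup\cK')$. An element of this set is $b+y$ with $b\in B_2^n$ and $y\in\conv\cK'$, and necessarily $b\in2\cK^\circ$. Hence
\begin{equation}\label{dual}
\mathcal A'\subset B_{X^*}\subset3\conv\mathcal A'.
\end{equation}

\step{Step I. The distance to Euclidean space.}
Choose $a$ with $h(a)=1$ and $|a|=\ell$. The vectors $x_i=(a_sg_{s,i})_s$ lie in $B_X$, and the vectors $y_i=(a_sg'_{s,i})_s$ lie in $B_{X^*}$. Let $D$ be the diagonal operator equal to $a_s/\sqrt{n_s}$ on the $s$-th block, so that $\tr D^2=\ell^2$.

Suppose that $T:X\to\ell_2^n$ has $\|T\|=1$ and $\|T^{-1}\|=d$. By (c),
$$
\|TD\|_{HS}^2\le\frac2N\sum|Tx_i|^2\le2,\qquad \|(T^{-1})^*D\|_{HS}^2\le\frac2N\sum|(T^{-1})^*y_i|^2\le2d^2 .
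$$
The Cauchy--Schwarz inequality gives $\tr D^2\le2d$. Thus
\begin{equation}\label{dist}
d(X,\ell_2^n)\ge\ell^2/2\ge c(\log\log n)^\beta .
\end{equation}

\step{Step II. An adapted Euclidean norm.}
Fix finitely many $z_k\in\mathcal A$ and $y_k\in\mathcal A'$, and weights $\omega_k\ge0$ with sum 1. If $z_k\in\cK$, write $z_k=Gc_k$ with $c_k$ sparse and $h(c_k)\le1$. Otherwise let $c_k=0$. Put
$$
p_i=\sum_k\omega_k\,h(c_k^i)^2,\qquad I_s=\{i:\ p_i\ge1/m_s\}\quad(s\le S+1).
$$
These sets increase with $s$, and $|I_s|\le m_s$. Let $\cL$ be the linear space of arrays whose $s$-th row is supported in $I_s$ for every $s$. All its elements are sparse. Define $\cL'$ in the same way from the $y_k$. The formula
$$
\|z\|_0^2=\inf_{c\in\cL}\bigl(|z-Gc|^2+h(c)^2\bigr)+\sup_{c'\in\cL',\ h(c')\le1}\langle z,G'c'\rangle^2
$$
defines a Euclidean norm on $\R^n$. The definition and (\ref{rip}) give
\begin{equation}\label{zero}
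\begin{array}{ll}
\|z\|_0\le\sqrt2\quad\mbox{for }z\in B_2^n\cap(\cK')^\circ,&\qquad \|Gc\|_0\le\sqrt2\,h(c)\quad\mbox{for }c\in\cL,\\[1mm]
\|z\|_0\le C\ell|z|\quad\mbox{for all }z,&\qquad \|Gc\|_0\le3|c|\quad\mbox{for sparse }c .
\end{array}
\end{equation}
The dual norm $\|\cdot\|_0^*$ satisfies the same four estimates, with primed and unprimed objects interchanged. For $y=G'c'$ with $c'\in\cL'$ this follows from the second term in the definition. In the other three cases, write $\langle z,y\rangle=\langle z-Gc,y\rangle+\langle Gc,y\rangle$ and use the first term.

Split the entries of $c_k$ into three arrays, according to whether $i\in I_s$, or $i\in I_{s+1}\setminus I_s$, or $i\notin I_{s+1}$. The first array lies in $\cL$, and by (\ref{bab}) its $h$-norm is at most $C$. The second has at most one nonzero entry in each column, so by (\ref{bab}) its Euclidean norm is at most $C$. Call the third array $a_k$. We obtain
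\begin{equation}\label{split}
z_k=\tilde z_k+Ga_k,\qquad \|\tilde z_k\|_0\le C,
\end{equation}
where $a_k$ is sparse and
\begin{equation}\label{light}
|a_k|\le\ell,\qquad |a_{k,s}|\le C,\qquad \sum_k\omega_k\,a_{k,s,i}^2\le\frac C{m_{s+1}}=\frac C{n_s^2}\quad\mbox{for all }s,i .
\end{equation}
In the same way $y_k=\tilde y_k+G'a'_k$, where $\|\tilde y_k\|_0^*\le C$ and the sparse arrays $a'_k$ satisfy (\ref{light}).

\step{Step III. Projections.}
Write $y\otimes z$ for the operator $x\mapsto\langle x,y\rangle z$, and let
$$
W_{st}=\sum_k\omega_k\,G'_ta'_{k,t}\otimes G_sa_{k,s}.
$$
We claim that the trace norm with respect to $|\cdot|$ satisfies
\begin{equation}\label{lowlow}
\|W_{st}\|_{S_1}\le Cn_1^{-1/24}\qquad(s,t\le S).
\end{equation}

Suppose first that $s=t$. Let $U\in O(n_s)$, and let $J$ be as in (b). The sparse rows satisfy $\|a_{k,s}\|_1\le\sqrt{m_s}\,|a_{k,s}|$. Hence
$$
|\langle G_sa_{k,s},UG'_sa'_{k,s}\rangle|\le C\bigl(\eta_sm_s+|1_Ja_{k,s}|+|1_Ja'_{k,s}|\bigr).
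$$
By (\ref{light}), the weighted sum over $k$ is at most $C(n_s^{-1/6}+|J|^{1/2}n_s^{-1})\le Cn_s^{-1/8}$. Taking the supremum over $U$ gives the claim.

Suppose next that $s<t$; the case $s>t$ is symmetric. For a unit vector $u\in\R^{n_t}$, let $J=\{j:\langle g'_{t,j},u\rangle^2>2\eta_t\}$. By (a), the Gram matrix of the corresponding vectors has norm at most $1+\eta_t|J|$. So $2\eta_t|J|\le1+\eta_t|J|$, that is, $|J|\le1/\eta_t$. It follows that
$$
\sum_k\omega_k\langle G'_ta'_{k,t},u\rangle^2\le C\bigl(\eta_tm_t+|J|n_t^{-2}\bigr)\le Cn_t^{-1/6}.
$$
Thus $\|W_{st}^*\|\le Cn_t^{-1/12}$. This operator bound is not quite enough, so we use the displayed inequality directly. If $U:\R^{n_t}\to\R^{n_s}$ is a contraction, summing over its $n_s\le n_t^{1/12}$ rows gives $\sum_k\omega_k|UG'_ta'_{k,t}|^2\le Cn_t^{-1/12}$. By the Cauchy--Schwarz inequality,
$$
\sum_k\omega_k\langle G_sa_{k,s},UG'_ta'_{k,t}\rangle\le Cn_t^{-1/24}.
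$$
This proves (\ref{lowlow}).

Now expand $v=\sum_k\omega_k\,y_k\otimes z_k$ using (\ref{split}). By (\ref{zero}), (\ref{light}) and (\ref{lowlow}), its trace norm as an operator on $(\R^n,\|\cdot\|_0)$ is at most
$$
C+C\ell+C\ell^2S^2n_1^{-1/24}\le C\ell .
$$
By (\ref{dual}), every operator on $X$ of nuclear norm at most 1 has the form $3v$ for suitable $z_k,y_k,\omega_k$. Such an operator therefore has trace at most $C\ell$ in absolute value on each of its invariant subspaces.

The projections onto a subspace $E$ form an affine space. The annihilator of its direction under trace duality consists of the operators that leave $E$ invariant. By the Hahn--Banach theorem, the least norm of a projection onto $E$ equals the supremum of $|\tr(v|_E)|$ over such operators of nuclear norm at most 1. Hence $\lambda(X)\le C\ell$.

The same proof applies to $X\oplus_2\ell_2^M$, uniformly in $M$. One takes the orthogonal sum of $\|\cdot\|_0$ with the norm of $\ell_2^M$, and includes the new components in $\tilde z_k$ and $\tilde y_k$. So every finite dimensional subspace of $X\oplus_2\ell_2$ is $C\ell$-complemented. By reflexivity we may take weak operator limits of projections, and the same then holds for every closed subspace. With (\ref{dist}) this gives
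$$
\lambda(X\oplus_2\ell_2)\le C\ell\le C\,d(X,\ell_2^n)^{1/2}.
$$

\step{Step IV. The weak Hilbert constant.}
By (\ref{dual}) and multilinearity, it suffices to estimate $\det(\langle z_k,y_l\rangle)$ for $z_1,\dots,z_r\in\mathcal A$ and $y_1,\dots,y_r\in\mathcal A'$. Apply Step II with $\omega_k=1/r$.

If $n_s\ge r$, the rows $a_{k,s}$ together involve at most $rm_s$ indices. So (\ref{light}) gives
$$
\sum_k\omega_k|a_{k,s}|^2\le Crm_sn_s^{-2}\le Cn_s^{-5/6},
$$
and these bounds are summable in $s$. There is at most one $s$ with $\sqrt r<n_s<r$, and for it $|a_{k,s}|\le C$. The blocks with $n_s\le\sqrt r$ have total dimension at most $2\sqrt r$.

By (\ref{zero}) and (\ref{split}), each $z_k$ is thus the sum of a vector in these small blocks and a vector $\hat z_k$, where $\sum_k\|\hat z_k\|_0^2\le Cr$. The same holds for the $y_l$ and the dual norm. So the matrix $(\langle z_k,y_l\rangle)$ differs from $(\langle\hat z_k,\hat y_l\rangle)$ by a matrix of rank at most $4\sqrt r$, and the latter has trace norm at most $Cr$. Lemma \ref{det} gives $w(X)\le C$. This completes the proof of Theorem \ref{sharp}. \qed

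\section{Appendix}

{\em Proof of Lemma \ref{uap}\ \ }
We use the determinant method of \cite{JP}. For an operator $a$ of finite rank, let $\nu(a)$ be the infimum of $\sum\|f_i\|\|x_i\|$ over the finite representations $a=\sum f_i\otimes x_i$. Expanding in principal minors gives
\begin{equation}\label{fred}
|\det(I+a)|\le\sum_{k\ge0}\frac{w^k\nu(a)^k}{k!}=e^{w\nu(a)}.
\end{equation}
By the Pietsch factorization theorem, a 2-summing operator $b$ can be written as $b_1b_2$, where $b_2$ maps $X$ into a Hilbert space, $\pi_2(b_2)=\pi_2(b)$ and $\|b_1\|\le1$. Then $\|b_2b_1\|_{HS}\le\pi_2(b)$. In particular the eigenvalues $\mu_j$ of a finite rank $b$ satisfy $\sum|\mu_j|^2\le\pi_2(b)^2$.

Suppose that $v=a+b$, where $a$ and $b$ have finite rank, $\rank v\le n$, $\nu(a)\le1$ and $\pi_2(b)\le1/n$. We claim that $|\tr v|\le13w$. We may assume that $\tr b=-\gamma\le0$. For $z\in[n/4,n/2]$ we have $\|zb\|\le1/2$ and
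$$
\det(I+zv)=\det(I+zb)\,\det\bigl(I+z(I+zb)^{-1}a\bigr).
$$
Since $|1+\mu|\le\exp(\operatorname{Re}\mu+|\mu|^2/2)$, the first factor is at most $e^{-n\gamma/4+1/8}$ in absolute value. By (\ref{fred}), the second is at most $e^{wn}$. The left side is a polynomial in $z$ of degree at most $n$, equal to 1 at $z=0$. By Chebyshev's inequality for polynomials, its maximum modulus on $[n/4,n/2]$ is at least $6^{-n}$. Thus $\gamma\le4w+8\le12w$, and the claim follows.

On the finite rank operators, consider the seminorm
$$
\inf\{\nu(a)+n\pi_2(b):v=a+b\}.
$$
By the claim, the trace has norm at most $13w$ on the operators with range in $E$. Extend it by the Hahn--Banach theorem. As $X$ is reflexive, the extension has the form $v\mapsto\tr(T_0v)$ for an operator $T_0$ on $X$. This operator fixes $E$, and $\|T_0\|\le13w$. Testing on $b=\sum f_i\otimes x_i$, with $(x_i)$ of weak $\ell_2$-norm at most 1, shows that $\pi_2(T_0)\le13wn$.

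Factor $T_0=b_1b_2$ as above, so that $T_0^2=b_1(b_2b_1)b_2$. Approximate the Hilbert--Schmidt operator $b_2b_1$ by an operator of rank at most $k=\lceil4(13wn)^4\rceil$. We obtain $T_0^2=T_1+T_2$ with
$$
\rank T_1\le k,\qquad \|T_2\|\le(13wn)^2/\sqrt k\le1/2 .
$$
The operator $T_E=(I-T_2)^{-1}T_1$ fixes $E$, has rank at most $k$, and has norm at most $2(13w)^2+1$. The same argument in $X^*$ gives an operator $T_F$ on $X$ that fixes $F$ and satisfies the same bounds. Finally, define $T$ by $I-T=(I-T_F)(I-T_E)$. \qed

\end{document}
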